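# Automorphism groups of Coxeter groups are of type VF

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every finitely generated Coxeter group $W$, the groups $\operatorname{Aut}(W)$ and $\operatorname{Out}(W)$ have finite-index subgroups with finite classifying spaces. In particular, they are finitely presented. This follows from a structure theorem: both groups are virtually iterated semidirect products of centralizers in parabolic subgroups and of Fouxe-Rabinovitch groups of amalgams over finite groups. We deduce that both groups satisfy the Tits alternative, and that each is virtually indicable when it is infinite.

## 1. Introduction

Throughout, $(W,S)$ is a Coxeter system with $S$ finite. A basic question is how far the group $W$ determines $S$. Nuida [21] used centralizers of reflections to show that $W$ often determines its set of reflections. Fioravanti [10] recently proved Mühlherr's Twist Conjecture, completing the solution of the isomorphism problem. We address the next question, the structure of $\operatorname{Aut}(W)$.

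The best previous results are the following.

- For all $W$, the group $\operatorname{Aut}(W)$ is finitely generated (Fioravanti [10]), and $\operatorname{Out}(W)$ is residually finite and virtually torsion-free (Carette [4]).
- $\operatorname{Out}(W)$ is finite if $W$ is $2$-spherical (Howlett–Rowley–Taylor [15]) or twist-rigid (Caprace–Przytycki [3]).
- For right-angled $W$, the group $\operatorname{Aut}(W)$ is finitely presented (Mühlherr [19]), and $\operatorname{Out}(W)$ satisfies the Tits alternative (Sale–Susse [22]).
- Outer automorphism groups of virtually compact special groups satisfy the Tits alternative and have finite virtual cohomological dimension (Fioravanti [9]). It is open whether all Coxeter groups belong to this class.
- $\operatorname{Aut}(W)$ is virtually indicable for large classes of $W$ (Varghese [23]). Varghese's conjecture in that paper predicts, in particular, that $\operatorname{Aut}(W)$ never has property (T) when $W$ is infinite.

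To my knowledge, even finite presentability of $\operatorname{Aut}(W)$ was open in general.

A group is of *type F* if it has a finite classifying complex, and of *type VF* if a finite-index subgroup is of type F. Write $\operatorname{ad}g$ for the map $x\mapsto gxg^{-1}$. An automorphism is *inner on* a subset if it agrees there with some $\operatorname{ad}g$. For a family $\mathcal P$ of subsets of $S$, let $\operatorname{Aut}(W;\mathcal P)$ be the group of automorphisms that are inner on each member of $\mathcal P$. Let $\operatorname{Out}(W;\mathcal P)$ be its image in $\operatorname{Out}(W)$.

**Theorem A.** *The groups $\operatorname{Aut}(W)$ and $\operatorname{Out}(W)$ are of type VF. More generally, so are $\operatorname{Aut}(W;\mathcal P)$ and $\operatorname{Out}(W;\mathcal P)$ for every $\mathcal P$. In particular, these groups are finitely presented, are of type $F_\infty$, and have finite virtual cohomological dimension.*

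A *block* is a group of one of the following two kinds.

- **(C)** The centralizer, in a parabolic subgroup $P\le W$, of a finite subgroup of $P$.
- **(FR)** The group of outer automorphisms of $P$ that are inner on each $H_i$, where $P=H_1*_F\cdots *_FH_m$ and $m\ge3$. Here $P$ and the $H_i$ are parabolic subgroups of $W$, and $F$ is a finite proper subgroup of every $H_i$.

**Theorem B.** *Each of $\operatorname{Aut}(W;\mathcal P)$ and $\operatorname{Out}(W;\mathcal P)$ has a finite-index subgroup*
$$(\cdots(\Lambda_1\rtimes\Lambda_2)\rtimes\cdots)\rtimes\Lambda_r,\qquad r\ge0,$$
*where each $\Lambda_i$ is of type F and is isomorphic to a finite-index subgroup of a block.*

**Theorem C.** *Let $G$ be $\operatorname{Aut}(W)$ or $\operatorname{Out}(W)$.*

1. *Every subgroup of $G$ is virtually polycyclic or contains a non-abelian free group.*
2. *If $G$ is infinite, then a finite-index subgroup of $G$ maps onto $\mathbb Z$. In particular, $\operatorname{Aut}(W)$ does not have property (T) when $W$ is infinite.*

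The proofs do not use the Twist Conjecture, so they also give an independent proof of finite generation.

**Method and credits.** We restrict automorphisms to a minimal virtually invariant parabolic subgroup $W_Q$ on which they induce infinitely many outer automorphisms. We show that the restriction map is virtually split and that its image is built from blocks. Its kernel is $\operatorname{Out}(W;\mathcal P\cup\{Q\})$, which allows an induction.

This scheme follows the work of Day and Wade [6] on right-angled Artin groups. Lemma 4.2 rests on an observation of Mihalik and Tschantz [18]. The graph $\Gamma$ of Section 4 and the chordality in Proposition 5.1 parallel the first step of [10], where minimal subsets are shown to be "shrubs". Lemma 3.1 is a variant of Caprace's grid lemma [2], proved with the imaginary cone (compare [8]). The main new step is the lifting of automorphisms from $W_Q$ to $W$, which uses Lemmas 3.2 and 4.3.

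## 2. Preliminaries

For $X\subseteq S$, put $W_X=\langle X\rangle$. The conjugates of these groups are the *parabolic* subgroups. Let $X^\perp$ be the set of elements of $S\setminus X$ that commute with all of $X$. The *components* of $X$ are those of its Coxeter diagram. The set $X$ is *spherical* if $W_X$ is finite, and *$2$-spherical* if all its two-element subsets are spherical. Let $X_\infty$ be the union of the nonspherical components of $X$.

We use the standard geometric representation, with simple roots $\alpha_s$ and invariant form $\alpha\cdot\beta$. Write $\Phi_X$ for the roots of $W_X$ and $r_\alpha$ for the reflection in $\alpha$. The *height* of a vector is the sum of its coordinates. A linear form is *dominant* if it is nonnegative on the simple roots.

The *half-space* of a root $\alpha$ is $\mathcal H(\alpha)=\{w\in W:w^{-1}\alpha>0\}$. The word distance $d(g,h)$ equals the number of half-spaces containing $g$ but not $h$. We say that $g$ *touches* a reflection $t$ if $g^{-1}tg\in S$. In that case, only the half-spaces of the two roots of $t$ separate $g$ from $tg$. If $\varphi=\operatorname{ad}g$ on $X\subseteq S$, then $g$ touches $\varphi(s)$ for all $s\in X$.

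We use the following standard facts; see [5, 17].

**(P1)** Intersections of parabolic subgroups are parabolic. A parabolic subgroup contained in $W_X$ is parabolic in $(W_X,X)$, and has smaller rank if it is proper. There are finitely many conjugacy classes of finite subgroups. The centre of $W$ is finite.

**(P2)** (Deodhar [7]; see [17, §3.1].) If $gW_Xg^{-1}\le W_Y$, then $g\in W_Yu$ for some $u$ with $uXu^{-1}\subseteq Y$. One can take $u=1$ unless $(X\cup\{s\})_\infty=X_\infty$ for some $s\in S\setminus X$. If $X=X_\infty$, then $C_W(W_X)=W_{X^\perp}$ and $N_W(W_X)=W_X\times W_{X^\perp}$.

**(P3)** The group $W$ embeds in some $\mathrm{GL}_n(\mathbb Z)$, by restriction of scalars. Hence $W$ and $\operatorname{Aut}(W)$ are residually finite. We fix a torsion-free characteristic subgroup $W_0$ of finite index.

**(P4)** (See [1].) For roots $\alpha,\beta$, we have $\alpha\cdot\beta\ge1$ if and only if $\mathcal H(\alpha)$ and $\mathcal H(\beta)$ are nested. For $\alpha\ne\pm\beta$, the following are equivalent: $|\alpha\cdot\beta|<1$; the product $r_\alpha r_\beta$ has finite order; all four sets $\mathcal H(\pm\alpha)\cap\mathcal H(\pm\beta)$ are nonempty. The set $\Omega$ of values of $\alpha\cdot\beta$ in $[-1,1]$ is finite. Only finitely many positive roots have height below a given bound.

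**(P5)** A $W$-orbit of linear forms contains at most one dominant form $f$. The stabilizer of $f$ is generated by the $s\in S$ with $f(\alpha_s)=0$.

**(P6)** (Perron–Frobenius.) Let $E\subseteq S$ be irreducible and nonspherical, and let $v=\sum_{s\in E}c_s\alpha_s\neq0$ with all $c_s\ge0$. If $v\cdot\alpha_s\ge0$ for all $s\in E$, then all these products vanish and $E$ is affine. An irreducible affine set with at least three elements is $2$-spherical, and its proper subsets are spherical.

**(P7)** The fixed set of a finite subgroup in the barycentrically subdivided Davis complex is a contractible subcomplex. The normalizer of the subgroup acts on it properly and cocompactly.

Two distinct reflections that are congruent modulo $W_0$ have product of infinite order. So (P4) gives the following.

**(P8)** Let $\gamma\ne\gamma'$ be roots with $r_\gamma\equiv r_{\gamma'}$ modulo $W_0$. If some element lies in both of their half-spaces and some element lies in neither, then $\gamma\cdot\gamma'\ge1$.

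## 3. Two lemmas on roots

**Lemma 3.1.** *Let $\gamma\ne\gamma'$ be roots with $\gamma\cdot\gamma'\ge1$. Let $\Sigma$ be the set of reflections $r_\beta$ with $\beta\cdot\gamma=\beta\cdot\gamma'\in(-1,1)$. Then $\Sigma\subseteq wW_Jw^{-1}$ for some $w$ and $J$ satisfying one of the following.*

1. *$(J_\infty)^\perp$ is nonspherical, and each element of $wW_J$ lies in exactly one of $\mathcal H(\gamma)$ and $\mathcal H(\gamma')$.*
2. *$J^\perp$ is nonspherical.*
3. *$J=E\cup E^\perp$, where $E$ is irreducible affine, $|E|\ge3$, and $r_\gamma,r_{\gamma'}\in wW_Ew^{-1}$.*

*Proof.* By symmetry, assume $\mathcal H(\gamma')\subsetneq\mathcal H(\gamma)$. Put $a=\gamma$, $b=-\gamma'$ and $\delta=a+b$. Then $\Sigma$ fixes $\delta$. Choose $w\in\mathcal H(a)\cap\mathcal H(b)$ minimizing the height of $w^{-1}\delta$. After translating by $w^{-1}$, we may assume $w=1$.

We have $\delta\cdot a=\delta\cdot b=1+a\cdot b\le0$. If $\delta\cdot\alpha_s>0$, then $\alpha_s\ne a,b$. So $sa$ and $sb$ are positive, while $s\delta$ has smaller height than $\delta$, a contradiction. Thus the form $f(v)=-\delta\cdot v$ is dominant. By (P5), the stabilizer of $\delta$ is $W_I$, where $I=\{s:\delta\cdot\alpha_s=0\}$.

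Suppose $a\cdot b<-1$. Then $f(a),f(b)>0$, so $W_I\subseteq\mathcal H(a)\cap\mathcal H(b)$. Let $D$ be the support of $\delta$, and write $\delta_X$ for the part of $\delta$ supported on $X$. Since $\delta\cdot\delta<0$, some component $D'$ of $D$ has $\delta_{D'}\cdot\delta_{D'}<0$. This component is nonspherical and is not contained in $I$.

Let $E$ be a nonspherical component of $I$. Since $I\setminus D\subseteq D^\perp$, either $E\subseteq D^\perp$ or $E\subseteq D$. In the second case,
$$\delta_E\cdot\alpha_s=-\delta_{D\setminus E}\cdot\alpha_s\ge0\qquad(s\in E).$$
By (P6) these products vanish, so $E$ is a component of $D$, different from $D'$. Hence $D'\subseteq(I_\infty)^\perp$, and (1) holds with $J=I$.

Suppose $a\cdot b=-1$. Then $r_a$ and $r_b$ fix $\delta$ and do not commute. So they lie in $W_E$ for a single component $E$ of $I$, which is affine by (P6). If $|E|=2$, then $W_E$ is infinite dihedral and contains no element of $\Sigma$. In that case (2) holds with $J=I\setminus E$. Otherwise (3) holds. ∎

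For $Q\subseteq S$, write each $g\in W$ as $\pi_Q(g)g'$, where $g'$ is the shortest element of $W_Qg$. The map $\pi_Q:W\to W_Q$ is $W_Q$-equivariant. For $\gamma\in\Phi_Q$, we have $g\in\mathcal H(\gamma)$ if and only if $\pi_Q(g)\in\mathcal H(\gamma)$. In particular, if $g$ touches $t\in W_Q$, then so does $\pi_Q(g)$. The next lemma treats the reflections outside $W_Q$. Put $\lambda=|\Omega|\,[W:W_0]$.

**Lemma 3.2.** *For each reflection $t\notin W_Q$, there is a coset $\rho_Q(t)=uW_Y$, with $u\in W_Q$ and $Y\subseteq Q$, such that:*

- *$C_{W_Q}(t)=uW_Yu^{-1}$;*
- *$d(\pi_Q(g),\rho_Q(t))\le\lambda$ for every $g$ that touches $t$.*

*For $x\in S\setminus Q$, we have $C_{W_Q}(x)=W_{Q\cap x^\perp}$.*

*Proof.* Let $\beta$ be the positive root of $t$. Then $W_Q\subseteq\mathcal H(\beta)$. Define $f(v)=-\beta\cdot v$ on the span of $\Phi_Q$. Choose $u\in W_Q$ minimizing the height of $u^{-1}\beta$, so that $u^{-1}f$ is dominant for $W_Q$. If $t\in S$, then $f$ is already dominant and we take $u=1$. Put $Y=\{q\in Q:f(u\alpha_q)=0\}$. An element of $W_Q$ centralizes $t$ exactly when it fixes $\beta$, so (P5) gives both statements about centralizers.

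For $v\in W_Q$, put
$$N(v)=\{\gamma\in\Phi_Q: v\in\mathcal H(\gamma),\ f(\gamma)<0\}.$$
The half-spaces of these roots do not contain $u$, so $N(v)$ is finite. If $N(v)$ is empty, then $v\in uW_Y$ by (P5). Otherwise it contains some $v\alpha_q$ with $q\in Q$, and $N(vq)=N(v)\setminus\{v\alpha_q\}$. Therefore $d(v,uW_Y)\le|N(v)|$.

Now let $g$ touch $t$, put $v=\pi_Q(g)$, and take $\gamma\in N(v)$. The half-space $\mathcal H(\beta)$ contains $W_Q$, while $\mathcal H(\gamma)$ does not. The half-space $\mathcal H(\gamma)$ contains both $g$ and $tg$, while $\mathcal H(\beta)$ does not. So they are not nested, and $0<\beta\cdot\gamma<1$.

If $|N(v)|>\lambda$, there are thus distinct $\gamma,\gamma'\in N(v)$ with $f(\gamma)=f(\gamma')$ and $r_\gamma\equiv r_{\gamma'}$ modulo $W_0$. By (P8), $c=\gamma\cdot\gamma'\ge1$. After possibly exchanging the two roots, choose $w\in W_Q$ in $\mathcal H(\gamma)\setminus\mathcal H(\gamma')$. Define a strictly increasing sequence by $p_0=0$, $p_1=1$ and $p_{n+1}=2cp_n-p_{n-1}$. The vectors $p_{n+1}\gamma-p_n\gamma'$ are roots of the infinite dihedral group $\langle r_\gamma,r_{\gamma'}\rangle$, and they all belong to $N(w)$. This contradicts the finiteness of $N(w)$. ∎

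If $C_{W_Q}(t)$ is finite, then the diameter of $\rho_Q(t)$ is bounded in terms of $(W,S)$.

## 4. Stable and rigid subsets

Let $\operatorname{Inn}(W)\le G\le\operatorname{Aut}(W)$. A parabolic subgroup $P$ is *stable* if its conjugacy class has finite $G$-orbit. It is *rigid* if the restrictions $\varphi|_P$, for $\varphi\in G$, fall into finitely many classes under conjugation in $W$. We apply both words to $X\subseteq S$ through $W_X$.

Rigid sets are stable, and subsets of rigid sets are rigid. Spherical sets are rigid by (P1).

Neither notion changes on passing to a finite-index subgroup of $G$. So in the proofs of Sections 4 and 5 we assume that $G$ fixes the class of each stable parabolic subgroup and is inner on each rigid one. In particular, $G$ preserves the set of reflections.

**Lemma 4.1.**

(a) *Let $\mathcal U$ be a conjugation-invariant family of parabolic subgroups. Suppose that $\varphi(P)$ lies in a member of $\mathcal U$ whenever $P\in\mathcal U$ and $\varphi\in G$. Then the maximal members of $\mathcal U$ are stable.*

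(b) *If $Q$ is stable, then so are its components and the sets $Q\cap x^\perp$ for $x\in S\setminus Q$. If also $Q=Q_\infty$, then $Q\cup Q^\perp$ is stable.*

(c) *A set is rigid if all its nonspherical components are rigid.*

(d) *Every $2$-spherical set is rigid.*

(e) *If $\sigma$ is a maximal rigid set and $gW_\sigma g^{-1}\le W_J$, then $\sigma\subseteq J$ and $g\in W_J$. In particular, $C_W(W_\sigma)$ is finite.*

*Proof.* (a) Let $P$ be maximal. Choose $P',P''\in\mathcal U$ with $\varphi(P)\le P'$ and $\varphi^{-1}(P')\le P''$. Then $P=P''$, so $\varphi(P)=P'$ is parabolic. There are only finitely many conjugacy classes of parabolic subgroups.

(b) Normalize $\varphi$ to preserve $W_Q$. It permutes the irreducible factors of $W_Q$, since these are generated by the connected components of the non-commutation graph on reflections. The group $\varphi(W_{Q\cap x^\perp})=C_{W_Q}(\varphi(x))$ is parabolic by Lemma 3.2. The last claim follows from (P2).

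(c) Let $U$ be a nonspherical component of $X$. By induction, $X\setminus U$ is rigid. Normalize $\varphi$ to be the identity on $U$, so that it preserves $W_{U^\perp}$. By (P2), its restriction to $X\setminus U$ lies in one of finitely many $W_{U^\perp}$-conjugacy classes. Conjugation by $W_{U^\perp}$ fixes $U$, so $X$ is rigid.

(d) The maximal subgroups of $W$ with property FA are the conjugates of the $W_X$ with $X$ maximal $2$-spherical [18]. So these subgroups are stable. Their outer automorphism groups are finite [15], so they are rigid.

(e) By (c), no $s\notin\sigma$ satisfies $(\sigma\cup\{s\})_\infty=\sigma_\infty$. Apply (P2). Taking $J=\sigma$ shows that $C_W(W_\sigma)$ is the centre of $W_\sigma$. ∎

Let $\Gamma$ be the graph on $S$ whose edges are the rigid pairs. Rigid sets are cliques of $\Gamma$.

A *separation* is a pair $(A,B)$ with $A\cup B=S$ such that every rigid set lies in $A$ or in $B$. It gives a splitting $W=W_A*_{W_{A\cap B}}W_B$. It *separates* $X$ if $X\not\subseteq A$ and $X\not\subseteq B$. This happens exactly when $W_X$ is not elliptic in the Bass–Serre tree, and then $X$ is not a clique.

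Let $\mathcal A$ be a $G$-invariant family of subgroups, closed under taking subgroups. Call $X$ *$\mathcal A$-inseparable* if no separation with $W_{A\cap B}\in\mathcal A$ separates $X$.

**Lemma 4.2.** *If $X$ is $\mathcal A$-inseparable, then $W_X$ is conjugate into $W_Y$ for some stable $\mathcal A$-inseparable set $Y$.*

*Proof.* Let $\mathcal T$ be the class of $W$-trees without inversions, with edge stabilizers in $\mathcal A$, in which all rigid parabolic subgroups are elliptic. This class is $G$-invariant.

We claim that $W_X$ is elliptic in every $T\in\mathcal T$. If not, then by Helly's theorem two elements of $X$ have fixed sets separated by an edge $e$. Let $A$ consist of the generators whose fixed sets meet one side of $e$, and let $B$ consist of those whose fixed sets meet the other side. Then $(A,B)$ is a separation that separates $X$, and $A\cap B$ fixes $e$. This is a contradiction.

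It follows that $\varphi(W_X)$ is elliptic in every $T\in\mathcal T$, for all $\varphi\in G$. The trees in $\mathcal T$ that come from separations have parabolic vertex stabilizers. So the smallest parabolic subgroup containing $\varphi(W_X)$ is elliptic in them. It is therefore conjugate to some $W_Y$ with $Y$ being $\mathcal A$-inseparable. Apply Lemma 4.1(a). ∎

**Lemma 4.3.** *Let $Q$ be stable. Let $x_0,\dots,x_{k+1}$ be a path in $\Gamma$ with endpoints in $Q$ and all other vertices outside $Q$. Put*
$$Y_0=\{x_0\},\qquad Y_i=Q\cap x_i^\perp\ \ (1\le i\le k),\qquad Y_{k+1}=\{x_{k+1}\}.$$
*Fix $0\le j\le k$, and put $X_1=\bigcup_{i\le j}Y_i$ and $X_2=\bigcup_{i>j}Y_i$. As $\varphi$ ranges over the elements of $G$ preserving $W_Q$, the pairs $(\varphi(W_{X_1}),\varphi(W_{X_2}))$ fall into finitely many classes under simultaneous conjugation in $W_Q$. In particular, $X_1\cup X_2$ is stable.*

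*Proof.* Choose $g_i$ with $\varphi=\operatorname{ad}g_i$ on $\{x_i,x_{i+1}\}$, and put $p_i=\pi_Q(g_i)$. Let $M_i$ be the group generated by $\varphi(Y_{i+1}\cup\dots\cup Y_{k+1})$. We show by descending induction that $M_i$ is generated by elements that move $p_i$ by at most $1+4\lambda(k-i)$.

For $i=k$, this holds because $p_k$ touches $\varphi(x_{k+1})$.

Suppose it holds for some $i\ge1$. Both $p_{i-1}$ and $p_i$ lie within $\lambda$ of $\rho=\rho_Q(\varphi(x_i))$. The group $C=\varphi(W_{Y_i})=C_{W_Q}(\varphi(x_i))$ acts transitively on $\rho$. For each point of $\rho$, it is generated by reflections touched by that point. So $C$ is generated by elements moving $p_{i-1}$ by at most $2\lambda+1$, and there is $c\in C$ with $d(p_{i-1},cp_i)\le2\lambda$. Since $M_{i-1}=\langle C,cM_ic^{-1}\rangle$, the induction step follows.

The same argument applies to the reversed path. Hence both groups $p_j^{-1}\varphi(W_{X_1})p_j$ and $p_j^{-1}\varphi(W_{X_2})p_j$ are generated by elements of length at most $1+4\lambda k$. This leaves finitely many pairs. ∎

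## 5. The minimal case

Recall that a graph is *chordal* if it has no induced cycle of length at least four.

**Proposition 5.1.** *Suppose that $S$ is not rigid, but every proper stable subset is rigid. Then $S$ is irreducible, $\Gamma$ is chordal, and the rigid sets are exactly the cliques. Let $V_1,\dots,V_m$ be the maximal cliques, so that $m\ge2$. If $m\ge3$, then:*

(a) *$W=H_1*_F\cdots*_FH_m$, where $H_i$ is conjugate to $W_{V_i}$ and $F$ is a finite proper subgroup of each $H_i$;*

(b) *there are no cliques $X_1,X_2$ with $X_1\cup X_2=S$ such that the simultaneous conjugacy class of $(W_{X_1},W_{X_2})$ has finite $G$-orbit.*

*Proof.* By Lemma 4.1(b)–(d), the set $S$ is irreducible and is not $2$-spherical.

**Step 1. Every set $J$ as in Lemma 3.1 is rigid.**

Let $E$ be irreducible affine with $|E|\ge3$. Then $E$ is rigid, so $E\cup E^\perp$ is stable. It is a proper subset of $S$, and hence rigid.

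Let $\mathcal U$ consist of the conjugates of these groups $W_{E\cup E^\perp}$ and of the groups $W_U$ with $U=U_\infty$ and $U^\perp$ nonspherical. Take such a $U$ and any $\varphi\in G$. The group $W_{U^\perp}$ has infinitely many reflections, so two of them are congruent modulo $W_0$. Write their images under $\varphi$ as $r_\gamma,r_{\gamma'}$, with $\gamma\cdot\gamma'\ge1$. The roots of $\varphi(U)$ are orthogonal to $\gamma$ and $\gamma'$. So Lemma 3.1 gives $\varphi(W_U)\le wW_Jw^{-1}$.

The group of each component of $U$ maps into a single irreducible factor, which must be infinite. In cases (1) and (2) of the lemma we may therefore replace $J$ by $J_\infty$. Thus $\mathcal U$ satisfies the hypothesis of Lemma 4.1(a). Its maximal members are proper and stable, so all its members are rigid. Lemma 4.1(c) completes the step.

**Step 2. Some separation $(A,B)$ with $A\cap B$ rigid separates $S$.**

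Suppose not. In this step, "bounded" means bounded in terms of $(W,S)$. For $\varphi\in G$ and each maximal rigid set $\mu$, choose $g_\mu$ with $\varphi=\operatorname{ad}g_\mu$ on $\mu$. Since $S$ is not rigid, we can choose $\varphi$ and maximal rigid sets $\sigma,\tau$ with $d(g_\sigma,g_\tau)$ as large as we like.

Consider the roots $\gamma$ with $g_\sigma\in\mathcal H(\gamma)$, $g_\tau\notin\mathcal H(\gamma)$ and $r_\gamma\notin\varphi(S)$. Each defines a separation
$$A=\bigcup_{g_\mu\in\mathcal H(\gamma)}\mu,\qquad B=\bigcup_{g_\mu\notin\mathcal H(\gamma)}\mu .$$
Let $\beta_s$ be the positive root of $\varphi(s)$. If $s\in K=A\cap B$, then $\varphi(s)$ is touched by elements of both $\mathcal H(\gamma)$ and $\mathcal H(-\gamma)$. So $|\beta_s\cdot\gamma|<1$ by (P4).

By the pigeonhole principle, we obtain an arbitrarily large set $\Psi$ of such roots with the same separation $(A,B)$, the same class of $r_\gamma$ modulo $W_0$, and the same values $\beta_s\cdot\gamma$ for $s\in K$.

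Take distinct $\gamma,\gamma'\in\Psi$. By (P8) and Lemma 3.1, we have $\varphi(W_K)\le wW_Jw^{-1}$. The set $J$ is rigid by Step 1, so $K$ is rigid. By assumption, $A=S$ or $B=S$. Exchanging $\sigma,\tau$ and negating $\Psi$ if necessary, assume $B=S$. Then $K=A\supseteq\sigma$, so $K=\sigma$. In particular, each element of $\sigma$ lies in another maximal rigid set.

After composing $\varphi$ with $\operatorname{ad}g_\sigma^{-1}$ and translating all the data, assume $g_\sigma=1$. Lemma 4.1(e) gives $J=\sigma$ and $w\in W_\sigma$. Case (1) of Lemma 3.1 is impossible, since $1\in\mathcal H(\gamma)\cap\mathcal H(\gamma')$. Case (2) is impossible, since $\sigma^\perp=\emptyset$ by maximality and Lemma 4.1(c).

So $\sigma=E\cup E^\perp$ with $E$ irreducible affine and $\gamma,\gamma'\in\Phi_E$. The component $E$ of $\sigma$ is determined by $\gamma$, so $\Psi\subseteq\Phi_E$. Therefore $p=\pi_E(g_\tau)$ has length at least $|\Psi|$.

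The graph $\Gamma\setminus\sigma$ is connected, since otherwise a separation with intersection $\sigma$ would separate $S$. For $x\notin\sigma$, the group $C_{W_E}(\varphi(x))=\varphi(W_{E\cap x^\perp})$ is finite. By Lemma 3.2, the points $\pi_E(g_\mu)$ with $x\in\mu$ are a bounded distance apart. By connectedness, all the points $\pi_E(g_\mu)$ with $\mu\ne\sigma$ are a bounded distance from $p$.

Each $s\in E$ is touched by one of these points. So $p^{-1}sp$ has bounded length for all $s\in E$. As $W_E$ has trivial centre, $p$ has bounded length. This is a contradiction when $\Psi$ is large.

**Step 3. Cliques are rigid, and $\Gamma$ is chordal.**

Let $\mathcal A$ be the family of subgroups of rigid parabolic subgroups. By Step 2 and Lemma 4.2, every $\mathcal A$-inseparable set is rigid. This includes all cliques. An induced cycle of length at least four remains connected when a clique is removed. Its vertex set would thus be $\mathcal A$-inseparable, and hence a clique, which is absurd.

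The maximal cliques of a chordal graph can be arranged in a tree so that those containing any given vertex form a subtree [11]. This expresses $W$ as a tree of groups with vertex groups $W_{V_i}$ and edge groups $W_{V_i\cap V_j}$. Let $T_0$ be its Bass–Serre tree.

From now on assume $m\ge3$. A graph consisting of a clique and one further vertex has at most two maximal cliques. Hence
$$\text{if $X$ is a clique and $X\cup\{v\}$ is stable, then $X\cup\{v\}$ is a clique.}\tag{5.1}$$

**Step 4. Proof of (a).**

Suppose that two maximal cliques contain the same irreducible nonspherical set $U$. Then $U\cup U^\perp$ is stable and proper, so it lies in a maximal clique $V$. Choose another maximal clique $V'\supseteq U$ and a vertex $v\in V'\setminus V$. If $\varphi\in G$ is the identity on $V$, then $\varphi=\operatorname{ad}g$ on $V'$ with $g\in W_{U^\perp}\le W_V$. So $V\cup\{v\}$ is stable, contrary to (5.1). Thus $T_0$ has finite edge stabilizers.

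Let $F$ be an edge group of least order. Apply Lemma 4.2 to the family $\mathcal A$ of subgroups of conjugates of $F$. Since $S$ is not $\mathcal A$-inseparable, all $\mathcal A$-inseparable sets are rigid. So for $i\ne j$, the set $V_i\cup V_j$ is separated by some $(A,B)$ with $W_{A\cap B}\in\mathcal A$. Necessarily $V_i\cap V_j\subseteq A\cap B$. Hence every edge group is conjugate to $F$.

Each $W$-orbit of edges therefore meets the fixed subtree $T_0^F$ in exactly one $N_W(F)$-orbit. The map $N_W(F)\backslash T_0^F\to W\backslash T_0$ goes from a connected graph to a tree and is bijective on edges, so it is an isomorphism. Lifting the quotient to $T_0^F$ gives a fundamental domain whose edge groups all equal $F$. This proves (a).

**Step 5. Proof of (b).**

Suppose that $X_1,X_2$ exist. Let $G'\le G$ consist of the automorphisms preserving both $W_{X_1}$ and $W_{X_2}$. Then $G'\operatorname{Inn}(W)$ has finite index in $G$. Let $X_0$ be the set of elements of $S$ with finite $G'$-orbit. For $i=1,2$ and any $Y\subseteq X_0$, the set $X_i\cup Y$ is stable. Repeated use of (5.1) shows that $X_1\cup X_0$ and $X_2\cup X_0$ are cliques.

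Choose a vertex $v_i$ of $T_0$ fixed by $W_{X_i}$. Then $v_1\ne v_2$. Let $s\in X_1$ and $t\in X_2$ be equal or adjacent, and let $\varphi\in G'$. The elements $\varphi(s)$ and $\varphi(t)$ fix a common vertex $y$, so both fix the median of $v_1,v_2,y$. Hence one of them fixes an edge of $[v_1,v_2]$.

Only finitely many elements of $W$ fix such an edge. So $G'$ is covered by finitely many cosets of the stabilizers of $s$ and $t$. By B. H. Neumann's lemma, one of these stabilizers has finite index. That is, $s\in X_0$ or $t\in X_0$.

It follows that every clique lies in $X_1\cup X_0$ or in $X_2\cup X_0$. This contradicts $m\ge3$. ∎

## 6. Lifting automorphisms

The following lemma uses an idea of Carette [4].

**Lemma 6.1.** *Let $P$ be a finitely generated Coxeter group and $P_0$ a torsion-free characteristic subgroup of finite index. Let $H_1,\dots,H_m\le P$ have finite centralizers. Let $A_1$ be the group of automorphisms that are the identity on $H_1$ and inner on every $H_i$. Then $A_1$ has a finite-index subgroup $\Lambda$ that embeds in $\operatorname{Out}(P)$ and has the following property. Each $\psi\in\Lambda$ equals $\operatorname{ad}g_i(\psi)$ on $H_i$ for a unique $g_i(\psi)\in P_0$, and*
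$$g_i(\psi\psi')=\psi(g_i(\psi'))\,g_i(\psi).\tag{6.1}$$

*Proof.* The elements of $A_1$ admitting conjugators in $P_0$ form a subgroup. Such conjugators are unique because the centralizers are finite, and this gives (6.1). If $\psi,\psi'\in A_1$ have conjugators $g_i\equiv g_i'$ modulo $P_0$, then $\psi^{-1}\psi'$ has the conjugators $\psi^{-1}(g_i'g_i^{-1})\in P_0$. So this subgroup has finite index. The kernel of $A_1\to\operatorname{Out}(P)$ is finite, and by residual finiteness a further finite-index subgroup meets it trivially. ∎

**Proposition 6.2.** *Suppose that $\mathcal P$ is the family of all sets that are rigid for $G=\operatorname{Aut}(W;\mathcal P)$, and that $S\notin\mathcal P$. Then there is $Q\notin\mathcal P$ such that, with $N=\operatorname{Out}(W;\mathcal P\cup\{Q\})$, the group $\operatorname{Out}(W;\mathcal P)$ has a finite-index subgroup $N\rtimes\Lambda$ or $(N\rtimes\Lambda')\rtimes\Lambda$. Here $\Lambda$ and $\Lambda'$ are isomorphic to finite-index subgroups of blocks.*

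*Proof.* Let $Q$ be a minimal stable set that is not rigid. Let $G_Q\le\operatorname{Aut}(W_Q)$ consist of the restrictions of the elements of $G$ that preserve $W_Q$. A subset of $Q$ that is stable for $G_Q$ is stable for $G$. By (P2), a subset of $Q$ is rigid for $G_Q$ if and only if it is rigid for $G$.

So Proposition 5.1 applies to $(W_Q,Q)$ and $G_Q$, and its graph is the subgraph of $\Gamma$ induced on $Q$. Let $V_1,\dots,V_m$ be the maximal cliques of $Q$, and put $O_Q=\operatorname{Out}(W_Q;\{V_1,\dots,V_m\})$.

The set $Q$ is irreducible and nonspherical. By (P2), restriction gives a well-defined homomorphism to $\operatorname{Out}(W_Q)$ from the stabilizer of the class of $W_Q$ in $\operatorname{Out}(W;\mathcal P)$. Its kernel is $N$. The preimage of $O_Q$ has finite index in $\operatorname{Out}(W;\mathcal P)$.

**Case 1: $m\ge3$.**

We claim that no two distinct nonadjacent vertices $a,b\in Q$ are joined by a path $a,x_1,\dots,x_k,b$ with all $x_i\notin Q\cup Q^\perp$. Otherwise, choose such a path with $k$ least over all pairs. Each $Y_i=Q\cap x_i^\perp$ is a proper stable subset of $Q$, and hence a clique. We define cliques $X_1,X_2$ as follows.

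- If $k\ge2$, put $X_1=\{a\}\cup Y_1\cup\dots\cup Y_{k-1}$ and $X_2=Y_k\cup\{b\}$. These are cliques by the minimality of $k$.
- If $k=1$ and $\{a\}\cup Y_1$ is a clique, put $X_1=\{a\}\cup Y_1$ and $X_2=\{b\}$.
- Otherwise, replace $b$ by a vertex of $Y_1$ not adjacent to $a$, and put $X_1=\{a\}$ and $X_2=Y_1$.

By Lemma 4.3, the set $X_1\cup X_2$ is stable. It is not a clique, so it equals $Q$. Now Lemma 4.3 contradicts Proposition 5.1(b), which proves the claim.

Thus, for each connected component $C$ of $\Gamma\setminus(Q\cup Q^\perp)$, the neighbours of $C$ in $Q$ lie in some $V_{i(C)}$. Apply Lemma 6.1 to the subgroups $W_{V_i}$ of $W_Q$, whose centralizers in $W_Q$ are finite by Lemma 4.1(e). The resulting group $\Lambda$ embeds with finite index in $O_Q$, which is a block by Proposition 5.1(a).

For $\psi\in\Lambda$, define $\tilde\psi$ on $S$ to be $\psi$ on $Q$, the identity on $Q^\perp$, and $\operatorname{ad}g_{i(C)}(\psi)$ on each $C$. Every clique of $\Gamma$ lies in a set $V_i\cup Q^\perp$ or $C\cup V_{i(C)}\cup Q^\perp$, and $\tilde\psi$ is a conjugation on each of these sets. So $\tilde\psi$ respects the Coxeter relations and is inner on every member of $\mathcal P$.

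By (6.1), the map $\psi\mapsto\tilde\psi$ is multiplicative, so each $\tilde\psi$ is an automorphism. This splits the restriction map over $\Lambda$ and gives the subgroup $N\rtimes\Lambda$.

**Case 2: $m=2$.**

Put $K=V_1\cap V_2$, $A_i=V_i\setminus K$ and $Z_i=C_{W_{V_i}}(W_K)$. No edge of $\Gamma$ joins $A_1$ to $A_2$, and $W_Q=W_{V_1}*_{W_K}W_{V_2}$. Letting $(z_1,z_2)$ act as $\operatorname{ad}z_i$ on $V_i$ defines a homomorphism $Z_1\times Z_2\to O_Q$.

*Its kernel is finite.* Suppose that $(z_1,z_2)$ acts as $\operatorname{ad}g$, with $g\in W_Q$. Then $g\in z_iZ(W_{V_i})$ for both $i$. So $g$ lies in the finite group $Z(W_K)$.

*Its image has finite index.* Let $T$ be the Bass–Serre tree, with base edge $e=[v_1,v_2]$. Represent an element of $O_Q$ by an automorphism $\psi$ that is the identity on $V_1$ and equals $\operatorname{ad}g$ on $V_2$. The stabilizer of each edge of $[v_1,gv_2]$ contains $W_K$, so it equals $W_K$ by (P1).

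Consider the $\psi$-equivariant map $T\to T$ sending $e$ linearly onto this segment. By the last observation it is locally injective, and hence injective. So the images of interior points of $e$ have stabilizer $\psi(W_K)=W_K$, and they are not vertices. The segment is therefore a single edge.

Thus each element of $O_Q$ has a representative preserving both $W_{V_i}$, unique up to conjugation by $W_K$. The resulting homomorphism $O_Q\to\operatorname{Out}(W_K)$ has finite image by (P2). Its kernel lies in the image of $Z_1\times Z_2$, as required.

So $(Z_1\cap W_0)\times(Z_2\cap W_0)$ embeds with finite index in $O_Q$. Let $O_0\le\operatorname{Out}(W;\mathcal P)$ be its preimage, and write the restriction map as
$$\zeta=(\zeta_1,\zeta_2):O_0\to(Z_1\cap W_0)\times(Z_2\cap W_0).$$

*Claim. If $\zeta_1$ is nontrivial, then $\zeta$ splits over $\Lambda\times1$ for some finite-index subgroup $\Lambda$ of $Z_1\cap W_0$ that also has finite index in a block of kind (C).*

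The claim finishes the proof. Indeed, put $\Lambda=1$ if $\zeta_1$ is trivial, and define $\Lambda'$ in the same way using $\zeta_2$. Then $\zeta^{-1}(\Lambda\times\Lambda')=(N\rtimes\Lambda')\rtimes\Lambda$ has finite index in $O_0$.

To prove the claim, let $R\subseteq V_1$ be minimal such that $W_R$ contains a finite-index subgroup $\Theta$ of $\zeta_1(O_0)$. Since $\Theta$ is infinite, $R$ is nonempty. By minimality, $R=R_\infty$.

Let $R'$ be a component of $R$. Then $R'\not\subseteq K$, since otherwise $\Theta$ would centralize $R'$ and lie in $W_{R\setminus R'}$. The set $R'\cup V_2$ is stable, because $\Theta$ normalizes $W_{R'}$. It is not a clique, so it equals $Q$. Hence $R$ is irreducible and contains $A_1$.

By (P2) and the minimality of $R$, we obtain:
$$\text{if a finite-index subgroup of $\Theta$ normalizes $W_Y$ and $Y\subsetneq R$, then $Y$ is spherical.}\tag{6.2}$$
In particular, $K\cap R$ is spherical. For $x\in K\setminus R$, Lemma 3.2 gives $\Theta\le W_{R\cap x^\perp}$. So $K\setminus R\subseteq R^\perp$. It follows that $Z=C_{W_R}(W_{K\cap R})$ is a block, and that it has finite index in $Z_1=Z\times Z(W_{K\setminus R})$.

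We show that no path in $\Gamma\setminus(K\cup R^\perp)$ joins $A_1$ to $A_2$. Suppose that $x_0,\dots,x_{k+1}$ is a shortest one. Then $k\ge1$, its interior vertices lie outside $Q$, and none of $x_2,\dots,x_{k+1}$ has a neighbour in $A_1$. Put $Y=R\cap x_1^\perp$, a proper subset of $R$. The stable set given by Lemma 4.3 is not a clique, so it equals $Q$. Therefore
$$R\subseteq\{x_0\}\cup Y\cup K.\tag{6.3}$$

Given $z\in\Theta$, choose $\varphi\in G$ equal to $\operatorname{ad}z$ on $V_1$ and to $\operatorname{ad}z'$ on $V_2$, with $z'\in Z_2$. Then $\varphi$ preserves $W_R$. For $0\le i\le k$, choose $g_i$ with $\varphi=\operatorname{ad}g_i$ on $\{x_i,x_{i+1}\}$. Put $g_{k+1}=z'$ and $p_i=\pi_R(g_i)$. The bounds below are independent of $z$.

The element $p_{k+1}$ lies in the finite group $W_{V_2}\cap W_R=W_{K\cap R}$. For $2\le i\le k+1$, both $g_{i-1}$ and $g_i$ touch $\varphi(x_i)$, and $R\cap x_i^\perp\subseteq K\cap R$ is spherical. So $d(p_{i-1},p_i)$ is bounded, by Lemma 3.2.

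Hence $p_1$ has bounded length, and there are finitely many possibilities for the coset $\rho_R(\varphi(x_1))$. The stabilizer of this coset is $\varphi(W_Y)=zW_Yz^{-1}$. So a finite-index subgroup of $\Theta$ normalizes $W_Y$, and $Y$ is spherical by (6.2).

Lemma 3.2 now shows that $p_0$ also has bounded length. Since $p_0$ touches $zx_0z^{-1}$, this reflection takes finitely many values. So a finite-index subgroup of $\Theta$ centralizes $x_0$, $Y$ and $K$. By (6.3) it is central in $W_R$, which is impossible. Thus no such path exists.

Let $C$ be the union of the connected components of $\Gamma\setminus(K\cup R^\perp)$ that meet $A_1$. For $z\in Z$, define $\tau_z$ to be $\operatorname{ad}z$ on $C$ and the identity on $S\setminus C$. Since $z$ centralizes $K\cup R^\perp$, the map $\tau_z$ is a conjugation on every clique. It equals $\operatorname{ad}z$ on $V_1\supseteq R$ and the identity on $V_2$. Hence $\tau_z\tau_{z'}=\tau_{zz'}$ for $z,z'\in Z$. This gives the required splitting, with $\Lambda=Z\cap W_0$. ∎

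## 7. Blocks are of type VF

**Proposition 7.1.** *Every block is of type VF.*

*Proof.* For kind (C), use (P3) and (P7). Let $O$ be the block associated with $P=H_1*_F\cdots*_FH_m$.

Consider the minimal $P$-trees without inversions, with finite edge stabilizers, whose elliptic subgroups are exactly the subgroups of conjugates of the $H_i$. A vertex of valence two is allowed only if its stabilizer exchanges the two edges. Order the isomorphism classes of these trees by collapse, and let $\mathcal K$ be the realization of this poset. It is the spine of a restricted deformation space, so it is contractible by Guirardel–Levitt [13, Theorem 6.1]. The group $O$ acts on $\mathcal K$.

Let $T$ be one of these trees. Since $P$ is generated by finitely many torsion elements, $P\backslash T$ is a finite tree. Lift it to $\Delta\subseteq T$, and write $P_v,P_e$ for stabilizers. The maximal elliptic subgroups are the conjugates of the $H_i$. Choose $v_i\in\Delta$ with $P_{v_i}$ conjugate to $H_i$.

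*The action is cocompact.* If $v\in\Delta$ and $P_v$ fixes only $v$, then $P_v$ is maximal elliptic, so $v$ is some $v_i$. This applies to the leaves of $\Delta$ and to vertices with infinite stabilizer. Cutting $\Delta$ at the $v_i$ and at its branch vertices therefore gives fewer than $2m$ arcs.

At an interior vertex $v$ of an arc, $P_v$ equals one of the two adjacent edge groups and properly contains the other. No edge group $P_e$ of an arc is larger than both of its neighbours in the arc. Otherwise $P_e$ would fix only $e$, so it would be maximal elliptic and an endpoint of $e$ would be some $v_i$. As finite subgroups have bounded order, the arcs have bounded length. So $\Delta$ has bounded size.

The vertex groups lie in finitely many conjugacy classes. Identify each of them, by a conjugation, with a fixed representative of its class. Each representative has finitely many conjugacy classes of finite subgroups. So only finitely many trees of groups occur, when edge monomorphisms are taken up to inner automorphisms of the vertex groups. Two $P$-trees with the same data differ by an automorphism of $P$ that is inner on every vertex group, and hence by an element of $O$. Each tree has finitely many collapses, so $O\backslash\mathcal K$ is compact.

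*Stabilizers.* The stabilizer $O_T$ fixes the leaves of $P\backslash T$, so it acts trivially on $P\backslash T$. Hence every simplex stabilizer is some $O_T$. Each $\varphi$ representing an element of $O_T$ is realized by a unique $\varphi$-equivariant automorphism $f$ of $T$.

Let $v\in\Delta$ have infinite stabilizer, and let $e$ be an edge of $\Delta$ at $v$. Normalize $\varphi$ to be the identity on $P_v$. This normalization is unique up to the finite centre $Z(P_v)$. Then $f(e)=ne$ for some $n\in N_{P_v}(P_e)$. Sending $[\varphi]$ to $n^{-1}$, for all such pairs $(v,e)$, defines a homomorphism
$$\theta:O_T\to\prod_{(v,e)}N_{P_v}(P_e)/P_eZ(P_v).$$

For $z\in C_{P_v}(P_e)$, consider the automorphism that is $\operatorname{ad}z$ on the vertex groups of $\Delta$ beyond $e$ and the identity on the others. Its image is $z^{-1}$ in the coordinate $(v,e)$ and is trivial in the other coordinates. So $\theta$ has image of finite index.

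The kernel of $\theta$ is finite. Given an element of the kernel, normalize $f$ to fix a chosen edge of $\Delta$. Suppose that $f(e)$ is known for some edge $e$ of $\Delta$, and let $v$ be an endpoint of $e$.

- If $P_v$ is finite, there are finitely many possibilities for $\varphi|_{P_v}$ and for the images of the other edges at $v$.
- If $P_v$ is infinite, write $\varphi|_{P_v}=\operatorname{ad}g$. Then $f(e')\in gZ(P_v)e'$ for every edge $e'$ of $\Delta$ at $v$. Taking $e'=e$ leaves finitely many possibilities for $g$, and hence for the other $f(e')$.

Proceeding through $\Delta$ leaves finitely many possibilities for $\varphi$.

By (P7), the group $N_{P_v}(P_e)/P_eZ(P_v)$ acts properly and cocompactly on the fixed set of $P_eZ(P_v)$ in the Davis complex of $P_v$. So $O_T$ acts properly and cocompactly on a product of contractible complexes. Every torsion-free finite-index subgroup of $O_T$ is therefore of type F.

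By [4], the group $O$ has a torsion-free subgroup of finite index. This subgroup acts cocompactly on the contractible complex $\mathcal K$. Its simplex stabilizers fix their simplices pointwise and are of type F. So it is of type F [12, §7.3]. ∎

## 8. Proofs of the theorems

**Proof of Theorem B.** Replacing $\mathcal P$ by the family of all sets rigid for $\operatorname{Aut}(W;\mathcal P)$ amounts to passing to a finite-index subgroup. We make this replacement and argue by descending induction on $|\mathcal P|$.

If $S\in\mathcal P$, then $\operatorname{Out}(W;\mathcal P)$ is trivial. Otherwise apply Proposition 6.2. By induction, $N$ has a finite-index subgroup $N'$ of the required form. In particular $N$ is finitely generated, so it has finitely many subgroups of each finite index.

In a semidirect product $N\rtimes\Lambda$, a finite-index subgroup $\Lambda^*$ of $\Lambda$ therefore normalizes $N'$. By Proposition 7.1, we may take $\Lambda^*$ to be of type F. Then $N'\rtimes\Lambda^*$ has finite index and has the required form. Applying this once or twice proves the theorem for $\operatorname{Out}(W;\mathcal P)$.

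Now apply Lemma 6.1 to the groups $W_\sigma$ with $\sigma$ maximal rigid, using Lemma 4.1(e). It shows that $\operatorname{Aut}(W;\mathcal P)$ has a finite-index subgroup $W_0\rtimes\Lambda$, where $\Lambda$ embeds with finite index in $\operatorname{Out}(W;\mathcal P)$. In the induction above, every factor can be chosen inside any prescribed finite-index subgroup. So we may take $\Lambda$ to have the required form. Since $W$ is itself a block and $W_0$ is of type F, the theorem follows. ∎

**Proof of Theorem A.** An extension of a group of type F by a group of type F is of type F. Apply Theorem B. ∎

**Proof of Theorem C.** Property (1) passes to subgroups, extensions and finite-index overgroups. If $G$ is infinite, then by Theorem B a finite-index subgroup of $G$ maps onto a finite-index subgroup of an infinite block. So it suffices to prove both statements for blocks.

Subgroups of $\mathrm{GL}_n(\mathbb Z)$ satisfy (1), by the theorems of Tits and Mal'cev. By Noskov–Vinberg [20], a subgroup of a finitely generated Coxeter group is virtually abelian or virtually maps onto a non-abelian free group. So its finitely generated subgroups satisfy (2). This settles kind (C).

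For kind (FR), let $P=H_1*_F\cdots*_FH_m$. Each $H_i$ fixes a unique vertex of the Bass–Serre tree, so its centralizer is finite. Take $\Lambda$ and $g_i$ from Lemma 6.1. Every $\psi\in\Lambda$ is the identity on $F$, so $g_i(\psi)\in C_P(F)\cap P_0$. This last group embeds in
$$\overline N=N_P(F)/F=N_1*\cdots*N_m,\qquad N_i=N_{H_i}(F)/F,$$
where the free product decomposition comes from the action on the subtree fixed by $F$. Write $\bar g$ for the image of $g$ in $\overline N$. Then $\psi$ acts on $\overline N$, and it equals $\operatorname{ad}\bar g_i(\psi)$ on $N_i$.

(1) Each $N_i$ has a finite-index subgroup that embeds in $W$. So all the $N_i$ embed in $L=\mathrm{SL}_n(\mathbb Z)$ for some $n\ge3$. Thus $\overline N$ embeds in the free product $\widehat L$ of $m$ copies of $L$.

Let $\psi$ act as $\operatorname{ad}\bar g_i(\psi)$ on the $i$th copy. By (6.1), this defines a homomorphism $\Lambda\to\operatorname{Aut}(\widehat L)$. It is injective, because the copies of $L$ have finite centralizers and $P_0$ is torsion-free.

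Horbez [14] proved that if the factors of a countable free product and their outer automorphism groups satisfy (1), then so does the group of outer automorphisms preserving the conjugacy class of each factor. This applies here, since $\operatorname{Out}(L)$ is finite [16]. The group $\widehat L$ satisfies (1) by Kurosh's theorem. Hence $\Lambda$ satisfies (1).

(2) Suppose first that at most one $N_i$ is nontrivial. Number the factors so that $\overline N=N_1$, and choose $\Lambda$ for this numbering. Then $\Lambda$ acts trivially on $\overline N$, and hence on $C_P(F)\cap P_0$. By (6.1), the map $\psi\mapsto(g_i(\psi)^{-1})_i$ embeds $\Lambda$ in the Coxeter group $P^m$, and [20] applies.

Otherwise, assume that $N_1$ and $N_2$ are nontrivial. They are residually finite, so they have nontrivial finite quotients $M_1$ and $M_2$. Let $\kappa:\overline N\to M=M_1*M_2$ be the induced map, which kills the other factors.

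The group $\Lambda$ acts on $M$ by automorphisms that are the identity on $M_1$. There are finitely many of these, because $\operatorname{Out}(M)$ and $C_M(M_1)$ are finite. Let $\Lambda'$ be the kernel of this action. By (6.1), the map $\psi\mapsto\kappa(\bar g_3(\psi))^{-1}$ is a homomorphism $\Lambda'\to M$.

Choose $z\in\langle H_1,H_2\rangle\cap C_P(F)\cap P_0$ with $\kappa(\bar z)$ of infinite order. For example, take a suitable power of a lift of $m_1m_2$, where $1\ne m_i\in M_i$. Let $\tau$ be the automorphism equal to $\operatorname{ad}z$ on $H_3$ and to the identity on the other $H_i$. Some power $\tau^k$, with $k\ge1$, lies in $\Lambda'$, and $g_3(\tau^k)=z^k$.

So $\Lambda'$ has infinite image in the virtually free group $M$. Hence a finite-index subgroup of $\Lambda'$ maps onto $\mathbb Z$. ∎
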